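\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[a4paper,hmargin=3cm,vmargin=3.2cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{thmmain}{Theorem~\ref{thm:main}}
\newtheorem*{thmcont}{Theorem~\ref{thm:cont}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{exmpl}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ids}{\mathcal{N}}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\Tr}{\mathcal{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\inter}{int}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

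\title{Equivariant bound states and the continuity\\ of the integrated density of states}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that in every dimension $d\ge2$ the integrated density of states of an ergodic Schr\"odinger operator $-\Delta+V$ with a smooth non-negative potential can have a jump. For general ergodic potentials, Simon's continuity problem therefore has a positive answer only on the line. The potential can be generated by any free action of $\Rd$. It is unbounded, but has finite moments of all orders $p<1$. In the plane this is optimal: we prove continuity whenever $V\ge0$ has finite mean, and no sublinear moment condition suffices. In dimension three we prove continuity under a moment of order $3/2$. The examples come from the scheme of Slutsky, Sodin and Wennman, which combines Borel toasts with Runge approximation. The role of Runge's theorem is played by a theorem which merges finitely many potential wells without splitting their common eigenvalue.
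\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Ergodic Schr\"odinger operators and the continuity problem}

The integrated density of states $\ids(E)$ of an ergodic Schr\"odinger operator $H_\omega=-\Delta+V_\omega$ counts the states of energy at most $E$ per unit volume. It jumps at $E$ exactly when this fixed number is almost surely an eigenvalue of $H_\omega$, and the multiplicity is then infinite.

On the line this cannot happen, because eigenvalues are simple \cite{PF}. Delyon and Souillard \cite{DS} showed that it cannot happen on $\mathbb Z^d$ either; see also Craig and Simon \cite{CS}. Neither of the first two arguments restricts the size of the potential. Proving continuity on $\Rd$, $d\ge2$, is Problem~14 in Simon's list \cite{Si}. For many random models it follows from a Wegner estimate, see for instance \cite{CHK}. The principal general result is due to Bourgain and Klein \cite{BK}, who proved log-H\"older continuity for bounded potentials in dimensions $d\le3$. Klein and Tsang \cite{KT} extended it to potentials in $L^\infty(\Rd)+L^p(\Rd)$ for suitable $p$. Unbounded stationary potentials lie outside that class.

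The familiar jumps occur in other models. They come from a magnetic field, as with Landau levels, or from compactly supported eigenfunctions, as in \cite{Fi,KLS}. For $-\Delta+V$ with locally bounded $V$, unique continuation excludes the second mechanism. A single such operator can have an eigenvalue of infinite multiplicity \cite{TE}, but Bourgain and Klein remark that it is ``hard to imagine'' how this could occur at a fixed energy for almost all members of an ergodic family. We show that it does occur once the potential is allowed to be unbounded, and we determine how unbounded it has to be in the plane.

\subsection{An equivariant construction of bound states}

Our starting point is the work of Slutsky, Sodin and Wennman \cite{SSW}, which develops an idea of Weiss \cite{We}. They construct entire functions and solutions of linear equations which depend equivariantly on a point of a free $\Rd$-action. Every orbit is exhausted by a nested family of regions, called a Borel toast. The solutions already built on the small regions inside a large one are merged by Runge's theorem, with summable errors. The limit is smooth and stationary, and it may have properties which stationary objects with finite mean cannot have.

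We use this scheme for a nonlinear problem in which the potential is the unknown. Put identical potential wells in the smallest regions. If the wells were separated by infinitely high walls, they would all contribute the same eigenvalue. Walls of finite height allow tunnelling, which splits this eigenvalue. Making the splitting small is of no use, since a jump requires it to vanish.

We cancel the tunnelling as follows. Two groups of wells are joined by thin channels to a round ball. The channels are tuned so that the eigenfunctions of one group enter the ball as odd functions with respect to a reflection, and those of the other group as even functions. The leading term of their interaction is then zero, and a transversality argument removes the remainder. Further channels give the merged group one odd and one even outlet, so that the step can be repeated. The outcome is Theorem~\ref{thm:runge}, our substitute for Runge's theorem. As in \cite{SSW}, we need it only as an existence statement, with no estimates and no measurable dependence on the data.

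\section{Our results}

\subsection{The main theorem}

\subsubsection{Standing assumptions}

\paragraph{1.} We fix $d\ge2$ and a Borel action $(x,\omega)\mapsto x\cdot\omega$ of $\Rd$ on a standard Borel space $\Omega$. A family of potentials is \emph{equivariant} if $V_{x\cdot\omega}(y)=V_\omega(x+y)$. For a locally integrable $V_\omega\ge0$, the operator $H_\omega=-\Delta+V_\omega$ is the form sum on $L^2(\Rd)$.

\paragraph{2.} Given an invariant probability measure on $\Omega$ with expectation $\E$, we put
\begin{equation}\label{eq:ids}
\ids(E)=\E\tr\bigl(\one_Q\,\one_{(-\infty,E]}(H_\omega)\,\one_Q\bigr),\qquad Q=[0,1]^d .
\end{equation}
This is finite, because the kernel of $e^{-H_\omega}$ is dominated by the free heat kernel. We abbreviate $\E f(V_\omega(0))$ to $\E f(V)$.

\paragraph{3.} We fix an increasing concave function $\Phi:[0,\infty)\to[0,\infty)$ with $\Phi(0)=0$ and $\Phi(t)/t\to0$ as $t\to\infty$. Such a function is subadditive.

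\subsubsection{The main result}

\begin{thmmain}
Suppose that the action is free. There are a number $E>0$ and an equivariant Borel map $\omega\mapsto V_\omega\in C^\infty(\Rd)$, with $V_\omega\ge0$, such that $E$ is an eigenvalue of $H_\omega$ for every $\omega\in\Omega$. For every invariant probability measure, $\ids$ has a jump at $E$ and $\E\Phi(V)<\infty$.
\end{thmmain}

The choice $\Phi(t)=\sum_{k\ge2}2^{-k}t^{1-1/k}$ gives a potential with finite moments of all orders $p<1$. If the action is the translation action on the configurations of a Poisson process, the potential is mixing.

\subsection{Lack of jumps under a moment condition}

The second theorem replaces boundedness in the continuity statement of Bourgain and Klein by a moment condition.

\begin{thmcont}
Let $d\in\{2,3\}$. If $V\ge0$ is a measurable equivariant potential and $\E V^{d/2}<\infty$, then $\ids$ is continuous.
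\end{thmcont}

Together, the two theorems give the exact condition in the plane.

\begin{corollary}
Let $\Psi:[0,\infty)\to[0,\infty)$ be increasing and concave, with $\Psi(0)=0$. The condition $\E\Psi(V)<\infty$ implies the continuity of $\ids$ for all smooth ergodic potentials $V\ge0$ on $\R^2$ if and only if $\lim_{t\to\infty}\Psi(t)/t>0$.
\end{corollary}

Our examples are unbounded, as they must be for $d\le3$. We make no claim about the version of Simon's problem for bounded potentials in dimensions $d\ge4$, or about moments of order $1\le p<3/2$ in dimension three.

\subsection{Related work}

The stability of multiple eigenvalues under a transversality condition is the method of Colin de Verdi\`ere \cite{CdV1,CdV2}, who followed an idea of Arnold. The closest finite-volume result known to us is that of Chen, Long and Zhang \cite{CLZ}, who construct planar domains whose $k$th Dirichlet eigenvalue has multiplicity $k$. We do not use it, since our induction has to merge wells which are given in advance and may be changed only slightly. The proof of Theorem~\ref{thm:cont} combines the complex quasi-momenta of Thomas \cite{Th}, a subharmonicity argument in the spirit of \cite{CS}, and the dyadic decomposition of Cwikel \cite{Cw}.

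\subsection*{Frequently used notation}

\begin{description}
\item[\normalfont\emph{ball}] A compact subset of $\Rd$ diffeomorphic to the closed unit ball. Euclidean balls are called \emph{round}.
\item[\normalfont\emph{patch}] A subset of the boundary of a ball which is diffeomorphic to the closed $(d-1)$-dimensional unit ball.
\item[\normalfont$\partial u$] The inward normal derivative of $u$ on the boundary of a ball.
\item[\normalfont$K(B,V)$] The kernel of $-\Delta+V$ on the ball $B$ with Dirichlet boundary conditions. Its elements are called \emph{zero modes}.
\end{description}
Functions on a ball are extended by zero, and $\|\cdot\|$ is the $L^2$-norm of a function. All functions are real-valued until Section~\ref{sec:cont}.

\section{Preliminaries}

\subsection{Borel toasts}\label{sec:toast}

Every free Borel action of $\Rd$ has a Borel toast whose regions are balls. This is \cite[Theorem~5]{Sl}, in the form given in \cite[Section~3.3]{SSW}; the name comes from \cite{GJKS}. We use the following statement.

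There are Borel sets $C_n\subseteq\Omega$, $n\ge0$, and Borel maps $\lambda_n$ from $C_n$ to countable families of balls. For $\omega\in\Omega$, call the sets $y+\lambda_n(y\cdot\omega)$, where $y\cdot\omega\in C_n$, the \emph{regions of level $n$}, and call $y$ the \emph{centre} of such a region. For every $\omega$ the following hold.
\begin{enumerate}
\item[(T1)] Regions of the same level are disjoint, and each region of level $n$ lies in one of level $n+1$.
\item[(T2)] Every compact set lies in the interior of some region.
\item[(T3)] There is a round ball $B_*$ centred at $0$ such that $y+B_*$ lies in the interior of every region with centre $y$.
\item[(T4)] The differences of centres belong to a countable subset of $\Rd$.
\end{enumerate}
The ball in (T3) and the countable set in (T4) do not depend on $\omega$.

\subsection{Stability of kernels}

Let $A$ and $A'$ be self-adjoint operators on $L^2(B)$ with compact resolvent. Let $K=\ker A$, and let $\Pi$ be the orthogonal projection onto $K$. If $A'+\Pi$ is invertible, define
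\begin{equation}\label{eq:eff}
U\phi=(A'+\Pi)^{-1}\phi,\qquad F(\phi,\psi)=\langle\phi-U\phi,\psi\rangle,\qquad \phi,\psi\in K .
\end{equation}
We call the symmetric form $F$ the \emph{effective form} of $A'$ relative to $A$.

\begin{lemma}\label{lem:eff}
If $F=0$, then $U$ is an isomorphism of $K$ onto $\ker A'$. If $A'=A+g$ with a small bounded function $g$, then $F(\phi,\psi)=\int g\phi\psi+O(\|g\|_\infty^2)$.
\end{lemma}

\begin{proof}
We have $A'U\phi=\phi-\Pi U\phi$, which vanishes if $F=0$. Conversely, $A'u=0$ implies $u=U\Pi u$. The second claim follows from the resolvent identity and $(A+\Pi)^{-1}\phi=\phi$.
\end{proof}

We say that $K$ has the \emph{Arnold property} if, for a basis $(\phi_i)$, the products $\phi_i\phi_j$, $i\le j$, are linearly independent. In that case $g\mapsto\int g\phi\psi$ maps some finite-dimensional subspace of $C_c^\infty(\inter B)$ onto the symmetric forms on $K$. The property persists when the basis is perturbed slightly in $L^2$.

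\begin{lemma}\label{lem:degree}
Let $G_n$ be continuous maps from a neighbourhood of $0\in\R^r$ to $\R^s$ which converge uniformly to a $C^1$ map $G$. If $G(0)=0$ and $dG(0)$ is onto, then for large $n$ there are zeros $\theta_n$ of $G_n$ with $\theta_n\to0$.
\end{lemma}

\begin{proof}
Restrict to a subspace on which $dG(0)$ is an isomorphism. On every small ball around $0$, the map $G$ has Brouwer degree $\pm1$. Hence so does $G_n$ for large $n$.
\end{proof}

\subsection{Boundary functionals}

We use unique continuation in the following form, which follows from \cite[Theorem~17.2.6]{Ho} after extension by zero. If $-\Delta u+Vu=0$ in the interior of a ball, $V$ is bounded, and $u=\partial u=0$ on a patch, then $u=0$.

Let $K$ be a finite-dimensional space of solutions of such an equation which vanish on the boundary near a patch $I$. For $f\in C_c^\infty(\inter I)$, put $\ell_f(u)=\int_I f\,\partial u\,dS$, and let
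\[
\cone(I)=\{\ell_f: f\ge0,\ f\ne0\}\subseteq K^* .
\]
Two patches $I,I'$ form an \emph{odd pair} for $K$ if $\cone(I)$ meets $-\cone(I')$. They form an \emph{even pair} if $\cone(I)$ meets $\cone(I')$.

\begin{lemma}\label{lem:cone}
The set $\cone(I)$ is open. An odd (even) pair remains odd (even) after a sufficiently small perturbation of the linear map $K\ni u\mapsto\partial u\in C(I\cup I')$.
\end{lemma}

\begin{proof}
Let $f\ge0$, $f\ne0$. By unique continuation, no non-zero $u\in K$ is annihilated by all the functionals $\ell_{\gamma f}$ with $\gamma\in C^\infty(I)$. Thus $\gamma\mapsto\ell_{\gamma f}$ maps a finite-dimensional space onto $K^*$. It continues to do so, with a uniformly bounded right inverse, after a small perturbation. So any small correction of $\ell_f$ can be achieved by replacing $f$ with $(1+\gamma)f\ge0$. Both claims follow.
\end{proof}

For a ball $T$ with Poisson kernel $P_T(x,y)$, let $k_T(y',y)$ be the inward normal derivative of $P_T(\cdot,y)$ at $y'\in\partial T$. For $y\ne y'$, this kernel is smooth and symmetric, and it is positive by Hopf's lemma.

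\section{A Runge-type theorem for zero modes}\label{sec:runge}

The goal of this section is Theorem~\ref{thm:runge}. After stating it, we describe the geometry of the construction in Section~\ref{sec:geom} and cancel the leading term of the tunnelling in Section~\ref{sec:weights}. In Section~\ref{sec:walls} we cancel all of it, using singular walls. These are made smooth in Section~\ref{sec:smooth}.

\subsection{Cells}

The next definition lists the properties which are carried through the induction.

\begin{definition}\label{def:cell}
Let $B$ be a ball, $V\in C_c^\infty(\inter B)$, and $N=\dim K(B,V)$. The pair $(B,V)$ is a \emph{cell} if the following hold.
\begin{enumerate}
\item[(C1)] $K(B,V)$ has the Arnold property.
\item[(C2)] There are $4N$ disjoint patches $I_i^\pm,J_i^\pm\subseteq\partial B$, $1\le i\le N$, such that the pairs $(I_i^+,I_i^-)$ are odd and the pairs $(J_i^+,J_i^-)$ are even. If $d=2$, they occur in the cyclic order
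\[
I_1^+,\dots,I_N^+,\ J_N^+,\dots,J_1^+,\ J_1^-,\dots,J_N^-,\ I_N^-,\dots,I_1^- .
\]
\end{enumerate}
\end{definition}

Reversing the orientation of $\partial B$ amounts to exchanging the labels $+$ and $-$, which does not affect (C2). The intersections of cones in (C2) are open and non-empty. Therefore $K(B,V)^*$ has bases $(\alpha_i)$ and $(\beta_i)$ with
\begin{equation}\label{eq:bases}
\pm\alpha_i\in\cone(I_i^\pm),\qquad \beta_i\in\cone(J_i^\pm).
\end{equation}

\begin{exmpl}\label{ex:seed}
Any pair $(B,0)$ is a cell with $N=0$. A round ball centred at $0$ also carries a cell with $N=1$. Indeed, its second Dirichlet eigenspace is spanned by functions $x_if(|x|)$, $1\le i\le d$. By first-order perturbation theory, adding the potential $-\delta x_1^2$ splits off a simple eigenvalue whose eigenfunction is odd in $x_1$. Subtract a constant to move this eigenvalue to $0$. Multiply the resulting negative potential by a cut-off which is even in $x_1$ and equals $1$ outside a thin boundary layer. The eigenvalue stays simple with an odd eigenfunction $\phi$, and it returns to $0$ when the potential is multiplied by a suitable constant close to $1$.

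The function $\partial\phi$ is odd and non-zero, so it changes sign. Take $I_1^+,J_1^+,J_1^-$ in a patch where it is positive (consecutively, if $d=2$), and take $I_1^-$ where it is negative.
\end{exmpl}

\begin{theorem}\label{thm:runge}
Let $(B_1,V_1),\dots,(B_m,V_m)$, $m\ge1$, be cells whose balls are disjoint and lie in the interior of a ball $R$. Let $Z\subseteq\bigcup_s\inter B_s$ and $Z'\subseteq\inter R$ be compact, and let $n\in\mathbb N$ and $\eta>0$. There is a cell $(B,V)$ with $Z'\cup\bigcup_sB_s\subseteq\inter B$ and $B\subseteq\inter R$ such that:
\begin{enumerate}
\item $V=\sum_sV_s+g+W$, where $g,W\in C_c^\infty(\inter B)$ satisfy
\[
\|g\|_{C^n}<\eta,\qquad W\ge0,\qquad W=0\text{ on }Z,\qquad \int\Phi(W)\,dx<\eta ;
\]
\item for every $s$ and $\phi\in K(B_s,V_s)$ there is $\phi'\in K(B,V)$ with $\|\phi'-\phi\|\le\eta\|\phi\|$.
\end{enumerate}
\end{theorem}

It suffices to treat $m=2$. If $m=1$, add a small ball with zero potential. If $m>2$, join $B_1$ to $B_2$ by an arc which avoids the other balls. A thin neighbourhood of their union with the arc is a ball in $\inter R$ which is disjoint from $B_3,\dots,B_m$. Merge the first two cells inside it with a smaller $\eta$, and use induction and the subadditivity of $\Phi$.

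We denote the two cells by $(B_a,V_a)$ and $(B_b,V_b)$, their kernels by $K_a$ and $K_b$, and the dimensions of these by $N_a$ and $N_b$. Put $K=K_a\oplus K_b$ and $N=N_a+N_b$. In the rest of this section, $\phi$ and $\psi$ denote elements of $K_a$ and $K_b$ respectively, and $(\phi_i)$, $(\psi_j)$ are bases. If one of the kernels is zero, the statements about its elements are void.

\subsection{Chambers and wires}\label{sec:geom}

Choose a ball $B\subseteq\inter R$ which contains $Z'\cup B_a\cup B_b$ in its interior, together with three small disjoint round balls $O_0,O_1,O_2\subseteq B\setminus(B_a\cup B_b)$. We require that $O_0\subseteq\inter B$, and that each of $O_1,O_2$ meets $\partial B$ in a spherical cap. Such a $B$ is obtained by shrinking $R$ slightly and adding two bumps. For each $O_r$, fix a reflection $y\mapsto\bar y$ in a hyperplane through its centre, which for $r=1,2$ preserves the cap. A \emph{mirror pair} is a pair of distinct points $y,\bar y$ of $\partial O_r\cap\inter B$.

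We join the five balls by disjoint arcs in the remaining part of $\inter B$. The arcs come in pairs, as follows.
\begin{center}
\begin{tabular}{llll}
 & from & to & index\\ \hline
(1) & $I_i^+,I_i^-\subseteq\partial B_a$ & $p_i,\bar p_i\in\partial O_0$ & $i\le N_a$\\
(2) & $J_j^+,J_j^-\subseteq\partial B_b$ & $q_j,\bar q_j\in\partial O_0$ & $j\le N_b$\\
(3) & $r_i,\bar r_i\in\partial O_0$ & a mirror pair on $\partial O_1$ & $i\le N_a$\\
(4) & $I_j^+,I_j^-\subseteq\partial B_b$ & a mirror pair on $\partial O_1$ & $j\le N_b$\\
(5) & $s_j,\bar s_j\in\partial O_0$ & a mirror pair on $\partial O_2$ & $j\le N_b$\\
(6) & $J_i^+,J_i^-\subseteq\partial B_a$ & a mirror pair on $\partial O_2$ & $i\le N_a$
\end{tabular}
\end{center}
For $d\ge3$, such arcs exist by general position.

For $d=2$, consider a model in which the discs are centred on the horizontal axis in the order
\[
O_2,\quad B_a,\quad O_0,\quad B_b,\quad O_1 .
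\]
By the cyclic order in (C2), we may place the patches of each cell symmetrically, with the $I$'s on the right, the $J$'s on the left, and the label $+$ above the axis. In the upper half-plane, draw the families (6), (1), (2), (4) as parallel arcs between neighbouring discs. Then draw (5) over $B_a$ and (3) over $B_b$. These arcs are disjoint. Reflect them in the axis, and transfer the picture to $B$ by a diffeomorphism.

The endpoints can still be moved slightly. Write $k=k_{O_0}$ and $k^\pm(y',y)=k(y',y)\pm k(y',\bar y)$. We arrange that the matrices
\begin{equation}\label{eq:rank}
\bigl(k^+(p_i,q_j)\bigr),\quad \bigl(k^-(q_j,p_i)\bigr),\quad \bigl(k^-(r_i,p_l)\bigr),\quad \bigl(k^+(s_j,q_l)\bigr)
\end{equation}
have maximal rank. Each of these conditions is open. It is also dense, because Poisson kernels with distinct poles are linearly independent, and hence so are their normal derivatives on any patch which avoids the poles.

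Thicken the arcs to disjoint balls in $\inter B$, called \emph{wires}, whose interiors avoid the five original balls. At each end, the boundary of a wire is made to contain a patch of the adjacent ball, called a \emph{window}. On $\partial B_a$ and $\partial B_b$ the windows are the patches in the table. On the round balls they are small patches around the endpoints.

The five balls and the wires are the \emph{chambers}, and $\Sigma$ is the union of their boundaries. Two chambers are adjacent if they share a window. In the resulting bipartite graph, the distances are
\begin{equation}\label{eq:dist}
\begin{array}{c|ccccc}
 & O_2 & B_a & O_0 & B_b & O_1\\ \hline
\text{from }B_a & 2&0&2&4&4\\
\text{from }B_b & 4&4&2&0&2
\end{array}
\end{equation}
and all shortest paths of length $4$ in this table pass through $O_0$.

\subsection{The choice of permeability}\label{sec:weights}

A \emph{weight} is a finite measure $w\ge0$ with compact support in the interiors of the windows, which has a smooth density on $\partial B_a\cup\partial B_b$. It is \emph{smooth} if it has a smooth density on all windows. We identify smooth measures with their densities.

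Given $w$ and $\phi\in K_a$, we define a measure $h_T^\phi$ on the boundary of each chamber $T$ at distance $j\in\{1,2,3,4\}$ from $B_a$. On a window shared with a chamber $T'$ at distance $j-1$, we put
\[
h_T^\phi=(\partial u)\,w .
\]
Here $u=\phi$ if $T'=B_a$, and otherwise $u$ is the Poisson integral of $h_{T'}^\phi$ in $T'$; the derivative is taken in $T'$. On the rest of $\partial T$ the measure is zero. The function $\partial u$ is smooth on the window, since the window is disjoint from the support of $h_{T'}^\phi$. The measures $h_T^\psi$ are defined in the same way, starting from $B_b$.

By the symmetry of the kernels $k_T$,
\begin{equation}\label{eq:X}
X_w(\phi,\psi):=\iint k\;dh_{O_0}^\phi\,dh_{O_0}^\psi=\int\partial\phi\;dh_{B_a}^\psi=\int\partial\psi\;dh_{B_b}^\phi .
\end{equation}
For $r=1,2$, let $L_r(\phi+\psi)$ be the Poisson integral of $h_{O_r}^\phi+h_{O_r}^\psi$ in $O_r$. In the interior of each of the two caps, fix $N$ disjoint patches on one side of the mirror, together with their mirror images. When $d=2$, these $4N$ patches can be labelled so as to have the cyclic order of (C2) on $\partial B$, with the $I$'s on $O_1$ and the $J$'s on $O_2$.

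\begin{lemma}\label{lem:weight}
There is a smooth weight with the following properties.
\begin{enumerate}
\item[\rm(W1)] $X_w=0$.
\item[\rm(W2)] If a matrix $c$ satisfies $\sum c_{ij}(\partial\phi_i)h_{B_a}^{\psi_j}=0$ and $\sum c_{ij}(\partial\psi_j)h_{B_b}^{\phi_i}=0$, then $c=0$.
\item[\rm(W3)] $L_1$ and $L_2$ are injective on $K$. The chosen pairs of patches on $O_1$ are odd for $L_1K$, and those on $O_2$ are even for $L_2K$.
\end{enumerate}
\end{lemma}

By \eqref{eq:X} and duality, (W2) says that the map $\gamma\mapsto X_{(1+\gamma)w}$ has a surjective differential at $0$. Here $\gamma$ ranges over a suitable finite-dimensional space of smooth functions on $\partial B_a\cup\partial B_b$, extended by zero to the other windows.

\begin{proof}
We first allow point masses. Suppose that a wire $T$ runs from a patch to a point $y$, and let $f\ge0$ represent the functional assigned to this patch in \eqref{eq:bases}. Put $w=f/k_T(\cdot,y)$ on the patch and $w=\delta_y$ at the other end. For a wire between two points $y'$ and $y$, put $w=\delta_{y'}/k_T(y',y)+\delta_y$. Then
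\[
h_{O_0}^\phi=\sum_i\alpha_i(\phi)(\delta_{p_i}-\delta_{\bar p_i}),\qquad
h_{O_0}^\psi=\sum_j\beta_j(\psi)(\delta_{q_j}+\delta_{\bar q_j}).
\]
The first measure is odd, the second is even, and $k$ is invariant under the reflection. This gives (W1).

On $I_i^+\subseteq\partial B_a$ we have $h_{B_a}^\psi=\zeta_i(\psi)f$, where $\zeta_i=\sum_jk^+(p_i,q_j)\beta_j$. By unique continuation, the first equation in (W2) implies that $\sum_jc_{lj}\zeta_i(\psi_j)=0$ for all $l$ and $i$. If $N_a\ge N_b$, the $\zeta_i$ span $K_b^*$ by \eqref{eq:rank}, and so $c=0$. If $N_b\ge N_a$, the same argument applies to the second equation and the second matrix in \eqref{eq:rank}.

Let $t_i,\bar t_i$ and $t_j',\bar t_j'$ be the endpoints on $\partial O_1$ of the wires (3) and (4). Then
\[
h_{O_1}^\phi+h_{O_1}^\psi=\sum_{i,l}k^-(r_i,p_l)\,\alpha_l(\phi)(\delta_{t_i}-\delta_{\bar t_i})+\sum_j\alpha_j(\psi)(\delta_{t_j'}-\delta_{\bar t_j'}).
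\]
By \eqref{eq:rank}, $L_1$ is injective. Its range consists of odd functions, so any patch in the cap forms an odd pair with its mirror image. In the same way, the wires (5) and (6) show that $L_2$ is injective and that its range consists of even functions. This gives (W3).

Now replace the point masses by smooth bumps of the same mass with shrinking supports, obtaining smooth weights $w_n$. All kernels involved are smooth on the sets where they are integrated. Hence the densities $h_{B_a}^\psi$ and $h_{B_b}^\phi$, the normal derivatives of $L_r(\phi+\psi)$ on the chosen patches, and the maps $\gamma\mapsto X_{(1+\gamma)w_n}$ converge uniformly (the last ones for $\gamma$ near $0$). Lemma~\ref{lem:degree} gives $\gamma_n\to0$ with $X_{(1+\gamma_n)w_n}=0$. Conditions (W2) and (W3) are open, the latter by Lemma~\ref{lem:cone}. So $(1+\gamma_n)w_n$ has all three properties for large $n$.
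\end{proof}

\subsection{Weakly permeable walls}\label{sec:walls}

Fix $w$ as in Lemma~\ref{lem:weight}. Let $\theta=(g,\gamma)$ be a small parameter, with $\gamma$ as above and $g$ in a finite-dimensional subspace of $C_c^\infty(\inter B_a\cup\inter B_b)$. By (C1), we can choose this subspace so that the pairs of forms $(\int g\phi\phi',\int g\psi\psi')$ exhaust all pairs of symmetric forms on $K_a$ and $K_b$.

Put $V_\theta=V_a+V_b+g$ and $w_\theta=(1+\gamma)w$. For $\eps>0$, let $A_{\eps,\theta}$ be the operator of the closed form
\[
\mathfrak q_{\eps,\theta}(u)=\int_B\bigl(|\nabla u|^2+V_\theta u^2\bigr)\,dx+\frac1\eps\int_\Sigma\frac{u^2}{w_\theta}\,dS .
\]
Its domain consists of those $u\in H_0^1(B)$ for which the last integral is finite; in particular, $u=0$ on $\Sigma\cap\{w=0\}$. For $\eps=0$ we require $u=0$ on all of $\Sigma$. Then $A_{0,\theta}$ is the direct sum of the Dirichlet operators on the chambers and of a positive operator on the rest of $B$. Thus $\ker A_{0,0}=K$. We let $\Pi$ be the projection onto $K$.

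\begin{lemma}\label{lem:apriori}
For all small $\eps$ and $\theta$, the operator $A_{\eps,\theta}+\Pi$ is invertible. Moreover, if
\[
\mathfrak q_{\eps,\theta}(u,v)+\langle\Pi u,v\rangle=\ell(v)
\]
for all $v$ in the form domain, then $\|u\|_{H^1}\le C\|\ell\|_{H^{-1}}$, with $C$ independent of $\eps$ and $\theta$.
\end{lemma}

\begin{proof}
If the estimate fails, there are $\eps_n\to0$, $\theta_n\to0$, $\ell_n\to0$ and solutions $u_n$ with $\|u_n\|_{H^1}=1$ which converge weakly to some $u$. Taking $v=u_n$ gives $\int_\Sigma u_n^2\,dS=O(\eps_n)$, so $u=0$ on $\Sigma$. Taking $v$ with $v=0$ on $\Sigma$ gives $(A_{0,0}+\Pi)u=0$, so $u=0$. Hence $u_n\to0$ in $L^2$. Now the choice $v=u_n$ gives $\|\nabla u_n\|\to0$, a contradiction. Invertibility follows, since the resolvent is compact.
\end{proof}

Let $U$ and $F$ be given by \eqref{eq:eff} with $A=A_{0,0}$ and $A'=A_{\eps,\theta}$. We expand $U\phi$ in powers of $\eps$. For a function $u$ which is smooth on each chamber, write $[u]$ for the sum of its two inward normal derivatives on a window. Put $u_0^\phi=(A_{0,\theta}+\Pi)^{-1}\phi$. Let $u_{j+1}^\phi$ vanish outside the chambers and solve, in each chamber $T$,
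\[
(-\Delta+V_\theta+\Pi)u_{j+1}^\phi=0\quad\text{in }T,\qquad u_{j+1}^\phi=w_\theta[u_j^\phi]\quad\text{on }\partial T .
\]
These problems are decoupled, because $\Pi$ acts separately on $B_a$ and $B_b$, and they are uniquely solvable for small $\theta$. Each $u_j^\phi$ is continuous on $B$, is smooth on each chamber, belongs to the form domain, and depends smoothly on $\theta$.

By induction, $u_j^\phi$ vanishes on the chambers at distance greater than $j$ from $B_a$. If $g=0$, then $u_0^\phi=\phi$, and on a chamber $T$ at distance exactly $j\le4$ the boundary value of $u_j^\phi$ is $h_T^\phi$, computed with the weight $w_\theta$.

Apply Green's formula in each chamber to $u=\sum_{j=0}^5\eps^ju_j^\phi$. The boundary terms telescope, and we get
\[
\mathfrak q_{\eps,\theta}(u,v)+\langle\Pi u,v\rangle=\langle\phi,v\rangle-\eps^5\int_{\{w>0\}}[u_5^\phi]\,v\,dS .
\]
Lemma~\ref{lem:apriori} and the trace inequality now give, uniformly in $\theta$,
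\begin{equation}\label{eq:exp}
U\phi=\sum_{j=0}^4\eps^ju_j^\phi+O(\eps^5)\qquad\text{in }H^1(B).
\end{equation}
The same holds for $\psi\in K_b$.

\begin{lemma}\label{lem:walls}
For small $\eps>0$ there are $\theta_\eps$, with $\theta_\eps\to0$, such that $U$ maps $K$ isomorphically onto $\ker A_{\eps,\theta_\eps}$. This kernel has the Arnold property and satisfies {\rm(C2)} on the chosen patches of $\partial B$. Moreover, $Uu\to u$ in $L^2$ for every $u\in K$ as $\eps\to0$.
\end{lemma}

\begin{proof}
By \eqref{eq:exp} and \eqref{eq:dist},
\[
F(\phi,\phi')=\langle\phi-u_0^\phi,\phi'\rangle+O(\eps),\qquad
\eps^{-4}F(\phi,\psi)=-\langle u_4^\phi,\psi\rangle+O(\eps),
\]
and $F(\psi,\psi')$ behaves like $F(\phi,\phi')$. The leading terms of the two diagonal blocks do not depend on $\gamma$. By Lemma~\ref{lem:eff}, they vanish at $g=0$, and their joint differential in $g$ is onto. For $g=0$, pairing the equation for $u_4^\phi$ in $B_b$ with $\psi$ gives
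\[
\langle u_4^\phi,\psi\rangle=\int_{\partial B_b}u_4^\phi\,\partial\psi\,dS=X_{w_\theta}(\phi,\psi).
\]
By (W1) and (W2), this vanishes at $\gamma=0$, and its differential in $\gamma$ is onto. So the three leading terms together form a map of $\theta$ which vanishes at $0$ and has a surjective differential there.

For fixed $\eps$, the form domain does not depend on $\theta$, and $F$ is continuous in $\theta$. Lemma~\ref{lem:degree} yields $\theta_\eps\to0$ with $F=0$. The first claim follows from Lemma~\ref{lem:eff}, and the last one from \eqref{eq:exp}.

Suppose that the Arnold property fails along a sequence $\eps\to0$. Then
\[
\sum a_{il}\,U\phi_iU\phi_l+2\eps^{-4}\sum c_{ij}\,U\phi_iU\psi_j+\sum b_{jl}\,U\psi_jU\psi_l=0
\]
for some matrices $a,b,c$, with $a$ and $b$ symmetric and $|a|+|b|+|c|=1$. Pass to a subsequence along which they converge. On $B_a$ we have $U\phi\to\phi$ and $\eps^{-4}U\psi\to u_4^\psi$ in $L^2$, where now $\theta=0$. The limiting matrices therefore satisfy
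\begin{equation}\label{eq:arnold}
\sum a_{il}\,\phi_i\phi_l+2\sum c_{ij}\,\phi_iu_4^{\psi_j}=0\quad\text{on }B_a .
\end{equation}
Take the normal derivative on $\partial B_a$, where $\phi_i=0$ and $u_4^{\psi_j}=h_{B_a}^{\psi_j}$. This gives the first equation in (W2). The same argument on $B_b$ gives the second, so $c=0$. Then \eqref{eq:arnold} and (C1) give $a=0$, and similarly $b=0$. This is a contradiction.

Finally, \eqref{eq:exp} and \eqref{eq:dist} show that
\begin{align*}
\eps^{-4}U\phi+\eps^{-2}U\psi&\to L_1(\phi+\psi)\quad\text{in }H^1(O_1),\\
\eps^{-2}U\phi+\eps^{-4}U\psi&\to L_2(\phi+\psi)\quad\text{in }H^1(O_2).
\end{align*}
Each left-hand side is a linear parametrization of $\ker A_{\eps,\theta_\eps}$ by $K$. The functions are harmonic in $O_r$ and vanish on the cap, so their normal derivatives converge uniformly on the chosen patches. Property (C2) follows from (W3) and Lemma~\ref{lem:cone}.
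\end{proof}

\subsection{Smoothing the walls}\label{sec:smooth}

\begin{proof}[Proof of Theorem~\ref{thm:runge}]
Fix a small $\eps$. Write $A=A_{\eps,\theta_\eps}$ and $V'=V_{\theta_\eps}$, so that $V'-V_a-V_b$ is small in $C^n$. Consider the finite measures
\[
\mu_j=\min\bigl\{j,(\eps w_{\theta_\eps})^{-1}\bigr\}\,\one_{\{\dist(\cdot,\partial B)>1/j\}}\,dS\quad\text{on }\Sigma .
\]
The forms of $-\Delta+V'+\mu_j$ on $H_0^1(B)$ increase to the form of $A$. By the monotone convergence theorem for forms \cite{Si78}, the resolvents at a large negative point converge strongly. They are positive and dominated by a compact operator, so they converge in norm.

Next, convolve $\mu_j$ with a non-negative mollifier of radius $\delta$. The trace map $H^{3/4}(\Rd)\to L^2(\Sigma)$ is bounded, and translations converge to the identity in the norm of operators $H^1\to H^{3/4}$. Hence, as $\delta\to0$, the mollified forms converge uniformly on bounded subsets of $H_0^1(B)$. The mollified measure has mass $M=\mu_j(\Sigma)$ and is carried by a set of volume $v\to0$. By Jensen's inequality, the integral of $\Phi$ of its density is at most $v\Phi(M/v)$, which tends to $0$.

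Choosing $\delta=\delta_j$ small enough, we obtain non-negative functions $W_j\in C_c^\infty(\inter B)$ such that $\int\Phi(W_j)\to0$ and $-\Delta+V'+W_j\to A$ in the norm resolvent sense. They vanish on $Z$ and on a fixed neighbourhood of the chosen patches, since these sets are at positive distance from $\Sigma\cap\inter B$.

Let $g$ range over a finite-dimensional subspace of $C_c^\infty(\inter B)$ given by the Arnold property of $\ker A$. The effective forms of $-\Delta+V'+W_j+g$ relative to $A$ converge, uniformly for small $g$, to that of $A+g$. By Lemmas~\ref{lem:eff} and~\ref{lem:degree}, there are $g_j\to0$ and isomorphisms
\[
U_j:\ker A\to K(B,V'+W_j+g_j)
\]
with $U_ju\to u$ in $L^2$.

For large $j$, the new kernel inherits the Arnold property. Near the chosen patches its elements are harmonic and vanish on $\partial B$. Their normal derivatives therefore converge uniformly on the patches, and Lemma~\ref{lem:cone} gives (C2). Thus $(B,V'+W_j+g_j)$ is a cell. It has both required properties if first $\eps$ is small and then $j$ is large.
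\end{proof}

\section{Equivariant potentials with a fixed eigenvalue}

We now run the induction of \cite{SSW} with Theorem~\ref{thm:runge} as the approximation step.

\begin{theorem}\label{thm:main}
Suppose that the action is free. There are a number $E>0$ and an equivariant Borel map $\omega\mapsto V_\omega\in C^\infty(\Rd)$, with $V_\omega\ge0$, such that $E$ is an eigenvalue of $H_\omega$ for every $\omega\in\Omega$. For every invariant probability measure, $\ids$ has a jump at $E$ and $\E\Phi(V)<\infty$.
\end{theorem}

\begin{proof}
Fix a toast as in Section~\ref{sec:toast}, and a cell $(B_*,V_*)$ with $N=1$ as in Example~\ref{ex:seed}. The \emph{children} of a region of level $n$ are the regions of level $n-1$ inside it. By (T1) and (T3), there are finitely many of them. For a region $R$ of level $n$, put
\[
R^\circ=\{x\in R:\dist(x,\partial R)\ge1/(n+1)\},\qquad \eta_n=2^{-n-2}.
\]

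\emph{The construction.} By induction on the level, we assign to each region $R$ a cell $(B_R,V_R)$ with $R^\circ\subseteq\inter B_R$ and $B_R\subseteq\inter R$. Suppose that $R$ has level $n$ and children $R_1,\dots,R_m$. Apply Theorem~\ref{thm:runge} to their cells, with $Z=\bigcup_sR_s^\circ$, $Z'=R^\circ$ and $\eta=\eta_n$. If $R$ has no children, apply it instead, with $Z=\varnothing$, to the translate of $(B_*,V_*)$ at the centre of $R$. We call this translate a \emph{seed}. In both cases, let $g_R$ and $W_R$ be the functions given by the theorem. All the resulting cells have non-zero kernels.

Define the \emph{type} of a region recursively. It consists of the level, the shape relative to the centre, and the types and relative centres of the children. There are countably many shapes, so by (T4) there are countably many types. The type is a Borel function on $C_n$, because the children of the region centred at $0$ can be found by testing whether $y\cdot\omega\in C_{n-1}$ for countably many fixed $y$. We apply Theorem~\ref{thm:runge} once for each type, and use translates of the result for all regions of that type. The construction is then Borel and equivariant.

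\emph{Convergence.} Fix $\omega$ and a closed round ball $D$ centred at $0$. By (T1) and (T2), for large $n$ there is a region $R_n$ of level $n$ with $D\subseteq R_n^\circ$. On $D$ we have $V_{R_{n+1}}-V_{R_n}=g_{R_{n+1}}$, and the $C^{n+1}$-norm of this function is less than $\eta_{n+1}$. Hence the $V_{R_n}$ converge in $C^\infty(\Rd)$ to a function $V^\infty_\omega$, which is Borel and equivariant in $\omega$.

Let $W_\omega^{(n)}$ be the sum of the $W_R$ over the regions of level $n$. By (T1), a region without children meets no region of lower level, so the seeds are disjoint. Put $E=\|V_*\|_\infty+1$ and $V_\omega=V_\omega^\infty+E$. Then
\begin{equation}\label{eq:bound}
0\le V_\omega\le2E+\sum_nW_\omega^{(n)} .
\end{equation}

\emph{The eigenfunction.} Start with a non-zero zero mode of one of the cells $(B_{R_n},V_{R_n})$. Theorem~\ref{thm:runge} gives successive zero modes $\phi_n\in K(B_{R_n},V_{R_n})$ with
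\[
\|\phi_{n+1}-\phi_n\|\le\eta_{n+1}\|\phi_n\| .
\]
They converge in $L^2(\Rd)$ to some $\phi$, which is non-zero because $\prod_n(1-\eta_n)>0$. Passing to the limit on each $D$, we get $(-\Delta+V_\omega)\phi=E\phi$ in the sense of distributions. A Schr\"odinger operator with a non-negative potential in $L^2_{\rm loc}$ is essentially self-adjoint on $C_c^\infty(\Rd)$ \cite[Theorem~X.28]{RS}. Hence $\phi$ is an eigenfunction of $H_\omega$.

\emph{The jump.} Fix an invariant probability measure, and let $P_\omega=\one_{\{E\}}(H_\omega)$. By \eqref{eq:ids}, the jump of $\ids$ at $E$ is $\E\tr(\one_QP_\omega\one_Q)$. If it were zero, then by invariance $P_\omega\one_{Q+y}=0$ almost surely for all $y\in\mathbb Z^d$. This is impossible, since $P_\omega\ne0$.

\emph{The moment.} Let $M(\omega,x)=\Phi(W_\omega^{(n)}(0))/|R|$ if $0$ and $x$ lie in the same region $R$ of level $n$, and let $M(\omega,x)=0$ otherwise. By invariance and Fubini's theorem,
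\[
\E\Phi(W^{(n)})=\E\int M(\omega,x)\,dx=\E\int M(x\cdot\omega,-x)\,dx .
\]
The last integral equals $|R|^{-1}\int\Phi(W_R)\le\eta_n/|B_*|$ if $0$ lies in a region $R$ of level $n$, and it vanishes otherwise. By \eqref{eq:bound} and subadditivity, $\E\Phi(V)<\infty$.
\end{proof}

\section{Lack of jumps under a moment condition}\label{sec:cont}

In this section we fix an invariant probability measure and prove the following result.

\begin{theorem}\label{thm:cont}
Let $d\in\{2,3\}$. If $V\ge0$ is a measurable equivariant potential and $\E V^{d/2}<\infty$, then $\ids$ is continuous.
\end{theorem}

We show that a jump survives conjugation of $H$ by $e^{\tau x_1}$, and that the kernel of the conjugated operator has small density when $\tau$ is large.

\subsection{The trace per unit volume}

The uniformly bounded measurable families of operators on $L^2(\Rd)$ which are equivariant under translations form, modulo null sets, a von Neumann algebra $\mathcal M$. The formula $\Tr(A)=\E\tr(\one_QA_\omega\one_Q)$ defines a normal trace on it; see \cite{LPV}. We put $\|A\|_2^2=\Tr(A^*A)$, so that $\|AA'\|_2$ is at most both $\|A\|_2\|A'\|$ and $\|A\|\|A'\|_2$. With $D=-i\nabla$, we have $\|\chi(D)\|_2^2=(2\pi)^{-d}\int|\chi|^2$.

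Since $H\ge0$, we may fix $E\ge0$. For $z\in\mathbb C$, consider the operator
\[
H(z)=H+2zD_1+z^2-E
\]
on the domain of $H$. It is closed, because $\|D_1u\|\le\|H^{1/2}u\|$. Let $\nu(z)$ be the trace of the projection onto its kernel. The jump of $\ids$ at $E$ equals $\nu(0)$.

\subsection{Complex quasi-momenta}

\begin{lemma}\label{lem:thomas}
For every $\tau>0$ we have $\nu(0)\le\nu(i\tau)<\infty$.
\end{lemma}

\begin{proof}
For real $t$ we have $H(t)=e^{-itx_1}H(0)e^{itx_1}$, so $\nu(t)=\nu(0)$.

Fix $r>\tau$. Let $\Pi=\one_{[0,\Lambda]}(H)$ and $\Pi'=1-\Pi$, so that $\Tr(\Pi)=\ids(\Lambda)<\infty$. For $|z|\le2r$,
\[
\|(2zD_1+z^2-E)H^{-1}\Pi'\|\le4r\Lambda^{-1/2}+(4r^2+E)\Lambda^{-1},
\]
which is less than $1/2$ if $\Lambda$ is large. Then $\Pi'H(z)\Pi'$ has a holomorphic inverse $G(z)$ on the range of $\Pi'$. The Schur complement
\[
F(z)=\Pi H(z)\Pi-4z^2\,\Pi D_1G(z)\Pi'D_1\Pi
\]
is a holomorphic function with values in $\Pi\mathcal M\Pi$, and $\Pi$ maps $\ker H(z)$ bijectively onto the kernel of $F(z)$ in the range of $\Pi$. By polar decomposition, the projection onto the latter kernel has trace $\nu(z)$. In particular, $\nu(z)$ is finite.

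For $0<\delta<1$, put $u_\delta(z)=\Tr\log(F^*F+\delta)$, computed in $\Pi\mathcal M\Pi$. This function is subharmonic, since
\[
\partial_z\partial_{\bar z}u_\delta=\delta\,\Tr\bigl((F^*F+\delta)^{-1}(F')^*(FF^*+\delta)^{-1}F'\bigr)\ge0 .
\]
There is a constant $C$, independent of $\delta$, such that $u_\delta\le C$ for $|z|\le r$ and $u_\delta\le C+\nu(0)\log\delta$ on $[-r,r]$. Let $h_r$ be the harmonic measure of $[-r,r]$ at the point $i\tau$ in the upper half of the disc $|z|<r$. The maximum principle gives
\[
u_\delta(i\tau)\le C+h_r\,\nu(0)\log\delta .
\]
By dominated convergence, $u_\delta(i\tau)/\log\delta\to\nu(i\tau)$ as $\delta\to0$. Hence $\nu(i\tau)\ge h_r\nu(0)$, and $h_r\to1$ as $r\to\infty$.
\end{proof}

\subsection{The kernel of the conjugated operator}

We have $H(i\tau)=p(D)+V$, where $p(\xi)=|\xi|^2-\tau^2-E+2i\tau\xi_1$. Put
\[
b(\xi)=(\tau^2+E-|\xi|^2)_+,\qquad m=b/|p|^2 .
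\]

\begin{lemma}\label{lem:cwikel}
If $\E V<\infty$, then
\[
\nu(i\tau)\le16(2\pi)^{-d}\,\E\int_{\{\xi:\,Vm(\xi)>1/64\}}Vm(\xi)\,d\xi .
\]
\end{lemma}

\begin{proof}
Write $v=V^{1/2}$, and let $P$ be the projection onto $\ker H(i\tau)$. For $u$ in this kernel, the real part of the identity $\langle H(i\tau)u,u\rangle=0$ gives
\begin{equation}\label{eq:energy}
\|vu\|^2\le\langle b(D)u,u\rangle .
\end{equation}
So $vP$ is bounded. It is injective on the range of $P$, because $p(D)$ is injective. For $\delta>0$, put
\[
Y=|vP|^{-1}\one_{[\delta,\infty)}(|vP|),\qquad S=vY .
\]
Then $Y\in\mathcal M$ takes values in $\ker H(i\tau)$, the operator $S$ is a partial isometry, and $\|S\|_2^2\uparrow\nu(i\tau)$ as $\delta\downarrow0$.

For $k\in\mathbb Z$, let $\Xi_k=\{4^{k-1}<m\le4^k\}$ and $\Pi_k=\one_{\Xi_k}(D)$. By \eqref{eq:energy},
\begin{equation}\label{eq:shells}
\|S\|_2^2\le\|b^{1/2}(D)Y\|_2^2\le\sum_k4^k\|\Pi_kp(D)Y\|_2^2 .
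\end{equation}
Split $v=v_k^-+v_k^+$, where $v_k^-=v\one_{\{V\le4^{-k-2}\}}$. We claim that
\begin{equation}\label{eq:tail}
\|\Pi_k(p(D)Y+v_k^-S)\|_2^2\le(2\pi)^{-d}\,|\Xi_k|\,\E(v_k^+)^2 .
\end{equation}

To see this, let $\chi\in C_c^\infty(\Rd)$, and let $\kappa$ be the convolution kernel of $\chi(D)$. Since $\E V<\infty$, all Schwartz functions almost surely belong to the form domain of $H$. Testing the equation $H(i\tau)Yf=0$ against translates of $\kappa$ gives
\[
\bigl(\chi(D)(p(D)Y+v_k^-S)f\bigr)(x)=-\int\kappa(x-y)\,v_k^+(y)\,(Sf)(y)\,dy .
\]
As a functional of $f$, the right-hand side has norm at most $\|\kappa(x-\cdot)v_k^+\|$. Squaring, integrating over $x\in Q$ and taking expectations, we obtain \eqref{eq:tail} with $\chi(D)$ and $\int|\chi|^2$ in place of $\Pi_k$ and $|\Xi_k|$. Now let $\chi\to\one_{\Xi_k}$ in $L^2$, with supports in a fixed bounded set. The operator $p(D)Y+v_k^-S$ becomes bounded after projection onto these frequencies, so \eqref{eq:tail} follows.

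Next, $\sum_k4^k\|\Pi_kv_k^-S\|_2^2=\|AS\|_2^2$, where
\[
A=\sum_{j+k\le-2}2^k\,\Pi_k\,v\one_{\{4^{j-1}<V\le4^j\}} .
\]
The terms with a fixed value of $j+k$ have mutually orthogonal ranges and supports, so their sum has norm at most $2^{j+k}$. Thus $\|A\|\le1/2$. Combining this with \eqref{eq:shells} and \eqref{eq:tail}, we get
\[
\|S\|_2\le\tfrac12\|S\|_2+\Bigl((2\pi)^{-d}\sum_k4^k|\Xi_k|\,\E(v_k^+)^2\Bigr)^{1/2}.
\]
On $\Xi_k$ we have $4^k<4m$, and $v_k^+\ne0$ implies $Vm>1/64$ there. Since $\|S\|_2$ is finite, the lemma follows as $\delta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cont}]
Let $\tau^2>E$. The function $m$ is supported in $\{|\xi|^2\le2\tau^2\}$ and satisfies $m\le1/|p|$. So $m(\xi)>s$ implies
\[
|\xi_1|<\frac1{2\tau s},\qquad \bigl||\xi|^2-\tau^2-E\bigr|<\frac1s .
\]
For $s\ge2\tau^{-2}$, the remaining coordinates of $\xi$ then lie in a shell of radius comparable to $\tau$ and of width $O(1/(\tau s))$. It follows that, for all $s>0$,
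\[
|\{m>s\}|\le C\min\{\tau^d,\tau^{d-4}s^{-2}\},\qquad
\int_{\{m>s\}}m\,d\xi\le C\min\{\tau^{d-2},\tau^{d-4}s^{-1}\}.
\]
Taking $s=1/(64V)$ and using Lemmas~\ref{lem:thomas} and~\ref{lem:cwikel}, we obtain
\[
\nu(0)\le C\,\E\min\{V\tau^{d-2},\,V^2\tau^{d-4}\}.
\]
For $d=2,3$, the minimum is at most $V^{d/2}$, and it tends to $0$ as $\tau\to\infty$. By dominated convergence, $\nu(0)=0$.
\end{proof}

\end{document}
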